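\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{quest}{Question}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Top}{\mathrm{Top}}

\title[Exotic forms standard at infinity]{Exotic spheres and symplectic forms\\ which are standard at infinity}
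\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in infinitely many dimensions, $\RR^{2N}$ carries a symplectic form which is standard at infinity and formally standard, but is not the pullback of the standard form by any compactly supported diffeomorphism. We also find compactly supported symplectomorphisms of the standard $\RR^{2N}$ which are isotopic to the identity smoothly but not symplectically. The examples come from the commutator of a family of Lagrangian knots with a family of diffeomorphisms representing an exotic sphere. After suspension this commutator contracts in two ways, and we detect the difference in Waldhausen's space of tubes.
\end{abstract}
\maketitle

\section{Introduction}

Gromov \cite{Gromov} showed that a symplectic form on $\RR^4$ which agrees with the standard form $\omega_0$ outside a compact set is the pullback of $\omega_0$ by a compactly supported diffeomorphism. He also showed that the group $\Symp^c(\RR^4)$ of compactly supported symplectomorphisms is contractible. In higher dimensions, the theorem of Eliashberg, Floer and McDuff \cite{McDuff} identifies the manifold underlying an aspherical filling of the standard contact sphere, but not its symplectic form. Exotic symplectic structures on $\RR^{2N}$ have long been known \cite{Gromov,SeidelSmith}. To our knowledge, no example was known which is standard at infinity.

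Dimitroglou Rizell and Evans \cite{DRE} used exotic spheres to produce such a form on $T^*(S^n\times S^1)$, together with a nontrivial symplectic mapping class. They transplanted both to Euclidean space and asked whether they stay exotic. We prove that both phenomena occur on Euclidean space. Throughout the paper, $p\geq 89$ is a prime.

\begin{mainthm}\label{thm:form}
Let $N=83p^2-84p-83$. There is a symplectic form $\omega$ on $\RR^{2N}$ such that:
\begin{enumerate}
\item $\omega=\omega_0$ outside a compact set;
\item $\omega$ is homotopic to $\omega_0$ through nondegenerate two-forms which are standard outside a compact set;
\item there is no compactly supported diffeomorphism $\chi$ with $\chi^*\omega=\omega_0$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{thm:symp}
Let $N=82p^2-81p-85$. There is an element of $\Symp^c(\RR^{2N})$ which is isotopic to the identity through compactly supported diffeomorphisms, but not through compactly supported symplectomorphisms.
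\end{mainthm}

\begin{rmk}
Our examples are new ones; we do not decide the fate of the particular candidates in \cite{DRE}. As in that paper, $\omega$ is a pullback of $\omega_0$ by a diffeomorphism with noncompact support. Thus Theorem \ref{thm:form} says that fillings of the standard sphere are not unique relative to the boundary. The dimensions exceed a million, and we have not tried to optimise them.
\end{rmk}

Both theorems follow from the existence of symplectomorphisms with knotted graphs.

\begin{mainthm}\label{thm:graph}
Let $(N,i)$ be $(83p^2-84p-84,\,1)$ or $(82p^2-81p-85,\,0)$. There is a class $\gamma\in\pi_i(\Symp^c(\CC^N))$ with the following property. For every integer $r$ prime to $p$, the Lagrangian plane in $\CC^{2N+i}$ given by the graph of $r\gamma$ (suspended, if $i=1$) cannot be taken to the standard plane by a compactly supported Hamiltonian isotopy.
\end{mainthm}

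Here is the idea. Let $f$ be a family of symplectomorphisms of $T^*\RR^n$, supported near the zero-section, which knots a cotangent fibre. Let $\phi$ be a family of compactly supported diffeomorphisms of $\RR^n$ representing an exotic sphere. The commutator of $f$ with the cotangent lift of $\phi$ has compact support. Parameters can be traded for extra dimensions. If we trade parameters of $\phi$, the knot becomes subcritical and can be undone. If we trade parameters of $f$, then $\phi$ unknots in the extra codimension. These two contractions of the commutator differ by a family of symplectomorphisms. We identify its graph with an explicit knot, built from the original knot, its mirror image and the exotic sphere.

\subsection{Relation to earlier work}

Commutators with transverse supports go back to the Milnor--Munkres pairing. Casals, Keating and Smith \cite{CKS} used that pairing to find exotic symplectomorphisms of a disc with a nonstandard symplectic form, and introduced a symplectic Gromoll filtration, to which our map $\sigma$ is related. The problem for the standard ball is discussed in \cite{DU}.

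The obstruction we use belongs to the theory of generating functions developed in \cite{EG,Kragh,ACGK,AACK,AIS}. The counterexample to the nearby Lagrangian conjecture in \cite{OpenAI} turned a nontrivial family of tubes into an embedded Lagrangian in $T^*(S^9\times S^{N-1})$, by separating its sheets with their momenta. Lemma \ref{lma:obstruction} and Proposition \ref{prp:knot} are versions of the two halves of that argument. The homotopy theory in Section \ref{sec:homotopy} follows Rognes \cite{Rognes} and Blumberg--Mandell \cite{BM}. The main new step is the passage from Lagrangian knots to symplectomorphisms in Section \ref{sec:main}.

\section{Preliminaries}

Families are smooth, are parametrised by cubes or Euclidean spaces, and are stationary near the boundary. Compact support is always uniform in the parameters. A family over $S^k$ is a family over $I^k$ which is trivial on $\partial I^k$.

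\subsection{Lagrangian suspension}\label{sec:susp}

\begin{dfn}
A \emph{knot} is a Lagrangian submanifold of $T^*\RR^d$, $d\geq2$, which is diffeomorphic to $\RR^d$ and agrees with the zero-section outside a compact set. The space of knots, based at the zero-section, is $\cK_d$.
\end{dfn}

Paths in $\cK_d$ are induced by compactly supported Hamiltonian isotopies. Let $L_\bs$, $\bs\in\RR^j$, be a family of knots which is trivial for large $\bs$. There is a unique knot $\Sigma L\subset T^*\RR^d\times T^*\RR^j$ projecting diffeomorphically onto $\bigcup L_\bs\times\{\bs\}$, the \emph{suspension} \cite{ALP}. Its momenta are the compactly supported Hamiltonians on $L_\bs$ which generate the partial derivatives of the family. We obtain maps $\pi_k\cK_d\to\pi_{k-j}\cK_{d+j}$, and call the case $j=k$ the \emph{total suspension}. The total suspension of a sum is obtained by placing those of the summands side by side.

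Write $(x,y;x',y')$ for the coordinates on $\overline{\CC}{}^n\times\CC^n$. Identify this space with $T^*\RR^{2n}$, so that the diagonal $\Delta$ is the zero-section and $(x,y')$ are the base coordinates. A function $S(x,y')$ defines the Lagrangian
\[\Gamma_S=\{(x,\partial_xS;\partial_{y'}S,y')\},\]
and $S_\Delta=\langle x,y'\rangle$ gives $\Delta$. Taking graphs makes $\cS_n:=\Symp^c(\CC^n)$ an open subspace of $\cK_{2n}$.

Now let $L_z\in\cK_{2n}$ be parametrised by $z\in Z=\CC^m$, which we identify with the diagonal $\Delta_Z$. The suspension of the slow family $L_{\epsilon z}$ is uniformly $O(\epsilon)$-close in $C^1$ to
\begin{equation}\label{eq:slow}
\textstyle\bigcup_z L_{\epsilon z}\times\{(z,z)\}.
\end{equation}
If the $L_z$ are graphs of symplectomorphisms $f_z$, then for small $\epsilon$ the suspension is the graph of a symplectomorphism $\sigma f$. So we have maps
\[\sigma\colon\pi_k\cS_n\to\pi_{k-2m}\cS_{n+m},\qquad
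\sigma\colon\pi_k(\cK_{2n},\cS_n)\to\pi_{k-2m}(\cK_{2n+2m},\cS_{n+m}).\]
Up to sign, they do not depend on which $2m$ parameters are used.

\begin{rmk}\label{rmk:slow}
(a) Any other knot which is $O(\epsilon)$-close to \eqref{eq:slow} is the graph of a small exact one-form over the suspension. Scaling that form gives a canonical isotopy. It is stationary where the two knots agree, and it consists of graphs if the $L_z$ are graphs. Hence any such family of knots may be used to compute $\sigma$.

(b) If every $f_z$ is the identity on a connected unbounded open set $A$, then the Hamiltonians vanish on $A$. So $\sigma f$ is the identity on $A\times Z$.
\end{rmk}

\subsection{Tubes}

A \emph{tube function} on $\RR^\nu$ is a $C^1$ function $q$ which is positively homogeneous of degree two, has no critical point except the origin, and is homotopic through such functions to a nondegenerate quadratic form. Up to a contractible choice, it is determined by the solid torus $T(q)=\{q\leq0\}\cap S^{\nu-1}$.

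Let $\cT$ be the colimit of the spaces of tube functions under addition of positive and negative squares. We take the component of the form $Q=|\zeta_+|^2-|\zeta_-|^2$ of signature zero. This is the model of Waldhausen's tube space used in \cite{AACK}; it is a connected H-space. The map $q\mapsto-q$ exchanges $T(q)$ with its complement and induces an involution $\kappa\mapsto\bar\kappa$ of $\pi_*\cT$. Let $\cH$ be the stable space of smooth $h$-cobordisms of a disc. We use the following results.

\begin{thm}\label{thm:tubes}
\begin{enumerate}[(i)]
\item \cite{Waldhausen,WJR} There is a homotopy fibre sequence $\cH\to\cT\to BG$, whose first map alters the boundary of $T(Q)$ by an $h$-cobordism on a disc. Moreover $\cH\simeq\Omega^\infty\HH$, where $K(\mathbb S)\simeq\mathbb S\vee\Sigma\HH$.
\item \cite{Igusa} For even $\nu\geq3j+10$, a class in $\pi_j\cH$ is represented in this way by tube functions on $\RR^\nu$.
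\item \cite{Bokstedt} The map $BO\to\cT$ given by quadratic forms is a rational equivalence.
\item \cite[\S2]{Vogell}, see also \cite[\S5]{ME}. On $\pi_*\cH$, the operation $\kappa\mapsto\bar\kappa$ of turning $h$-cobordisms upside down is induced by a self-map $\iota$ of the spectrum $\HH$. Up to a global sign, $\iota$ comes from Spanier--Whitehead duality.
\end{enumerate}
\end{thm}

Negating a quadratic form exchanges its negative eigenspace with the orthogonal complement. So (iii) implies that $\iota=-1$ on $\pi_*\cH\otimes\QQ$.

\begin{dfn}
A knot $L\in\cK_d$ \emph{carries} $\kappa\in\pi_d\cT$ if it is generated by a function
\[G(a,\zeta)=q_a(\zeta)-\langle v(a),\zeta\rangle+h(a),\qquad (a,\zeta)\in\RR^d\times\RR^\nu,\]
of the following kind. The $q_a$ are tube functions, smooth for $\zeta\neq0$, equal to $Q$ for $a$ outside a compact set $A$, and representing $\kappa$. The maps $v$ and $h$ have compact support, and $v\neq0$ on $A$.
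\end{dfn}

\begin{rmk}\label{rmk:carry}
Suppose $L\in\cK_d$ carries $\kappa$. Its \emph{mirror}, obtained by negating the momenta, is generated by $-G$ and carries $\bar\kappa$. Next, let $M$ be a closed manifold and $M\times\RR^d\subset\RR^{d'}$ an open embedding. Then $M\times L$, extended by the zero-section, is generated by the pullback of $G$. It carries the composite of $\kappa$ with the Pontryagin--Thom collapse. If $\kappa$ comes from $\cH$, this composite is the product $\kappa\cdot[M]$ with the framed bordism class of $M$. Finally, classes carried in disjoint regions add.
\end{rmk}

\begin{lma}\label{lma:obstruction}
If $L$ carries $\kappa$ and is isotopic to the zero-section, then $\kappa$ lies in the image of $\pi_dBO$.
\end{lma}
\begin{proof}
Smooth $G$ near $\zeta=0$, away from its critical locus. Then $G$ equals $Q$ for large $a$, the $\zeta$-gradient of $G-q$ is bounded, and $\partial_aG=O(1+|\zeta|^2)$. We first check that the usual lifting argument \cite{Sikorav} preserves these properties.

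A $C^1$-small compactly supported Hamiltonian diffeomorphism has a compactly supported generating function $S$. The image of $L$ is generated by
\[G(a+\chi(\zeta)\varrho(a'),\zeta)-\langle a',\zeta'\rangle+S(a,\zeta'),\]
with fibre variables $(\zeta,a',\zeta')$. The standard formula has $a'$ in place of $\chi\varrho$. We take $\varrho$ compactly supported and equal to the identity on a ball containing the values of $\partial_{\zeta'}S$. We take $\chi$ compactly supported and equal to one on a large ball, with $|\zeta||\nabla\chi|$ small. Since $|\nabla q|\geq c|\zeta|$, these cut-offs do not change the critical locus. The new function has the three properties, with $q$ stabilised by a hyperbolic form.

After finitely many steps, $G$ generates the zero-section. Then each $G_a$ has just one critical point, with nondegenerate Hessian $Q_a$. Add positive squares until $\nu\geq2\,\mathrm{index}(Q_a)+d+3$. After an approximation and a cut-off far from the origin, $G_a=q_a$ outside a ball.

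Consider the stabilised torus $T(q_a-t^2)\subset S^\nu$. In the affine chart on either hemisphere it is $\{q_a\leq1\}$, and its complement is a collar on part of the equator. Push away one of these two collars. This gives an isotopy, continuous in $a$, from $T(q_a-t^2)$ to
\[\{G_a\leq C\}\cup\{|\zeta|\geq C'\}\subset\RR^\nu\cup\{\infty\},\qquad 1\ll C\ll C',\]
with corners rounded. Choose a downward gradient-like field for $G_a$ which points out of the ball along $\{|\zeta|=C',\ q_a\leq C\}$. This is possible because the radial field descends where $q_a<0$, and the spherical gradient is nonzero near $q_a=0$.

The flow isotopes our region onto the union of $\{|\zeta|\geq C'\}$ and a tubular neighbourhood of the descending disc. By general position, the family of descending discs is isotopic to the family of linear discs in the negative eigenspaces of $Q_a$. The same description applies to $T(Q_a-t^2)$. So $\kappa$ is represented by the forms $Q_a$.
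\end{proof}

\subsection{Two classes of $h$-cobordisms}\label{sec:homotopy}

Put $b=2p^2-2p-2$, and let $\beta=\beta_1\in\pi^s_b$ be the first $p$-torsion class outside the image of $J$. By Serre's $p$-local suspension theorem, $\beta$ desuspends to a class of order $p$ on $S^{2p+1}$. We write $\circ\,\beta$ for precomposition with its suspensions.

In degrees below $(p-1)b$, the $p$-torsion of $\pi_*^s$ is spanned by two kinds of element \cite[\S4.4]{Ravenel}. The image of $J$ lies in degrees congruent to $-1$ modulo $2p-2$. The other elements are products of $r\geq1$ members of the $\beta$-family, possibly multiplied by $\alpha_1$. Hence:
\begin{enumerate}
\item[(V)] If $1\leq r\leq p-2$, $0<d<rb$, and $d\equiv-2r$ or $-2r-1 \pmod{2p-2}$, then $\pi_d^s$ has no $p$-torsion.
\end{enumerate}

\begin{prp}\label{prp:class}
Let $j_0$ be $b-2p-1$ or $b+2p-6$. There is a class $\kappa_0\in\pi_{j_0}\cH$ of $p$-power order such that $(\kappa_0-\bar\kappa_0)\beta^k\neq0$ for $0\leq k\leq82$.
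\end{prp}
\begin{proof}
Complete all spectra at $p$. This loses no $p$-torsion, as the groups $\pi_*\cH$ are finitely generated. Let $P$ be the summand of $\Sigma^\infty\mathbf{CP}^\infty$ with one cell in each dimension $2p-6+r(2p-2)$, $r\geq0$ \cite{MNT}. Let $P'$ be its skeleton $r\leq p-3$.

We first factor the inclusion $P'\to P$ through $\HH$. We have $TC(\mathbb S)\simeq\mathbb S\vee\Sigma\mathbf{CP}^\infty_{-1}$ by \cite{BHM}, so the cyclotomic trace gives a map $K(\mathbb S)\to\Sigma P$. By (V), every map from $P'$ to $S^{-1}$ or $S^1$ is null. Hence $\Sigma P'\to\Sigma P$ lifts to $TC(\mathbb S)$, and any further lift to $K(\mathbb S)$ lands in $\Sigma\HH$.

By \cite{Dundas}, the cofibre $C$ of the trace is the same for $\mathbb S$ as for $\ZZ$. It is therefore enough to show that $\pi_{2c+1}C=0$ for positive $c\equiv-2\pmod{p-1}$. By \cite{HM} and \cite[Chapter VI]{Weibel}, the trace for $\ZZ$ in degrees $2c+1$ and $2c$ is the restriction map
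\[H^i(\ZZ[1/p];\ZZ_p(c+1))\to H^i(\QQ_p;\ZZ_p(c+1)),\qquad i=1,2.\]
By the Poitou--Tate sequence \cite{NSW}, this is onto for $i=1$ and injective for $i=2$, provided that $H^1(\ZZ[1/p];\QQ_p/\ZZ_p(-c))=0$. The subgroup killed by $p$ in the last group is a quotient of $H^1(\ZZ[1/p];\ZZ/p(2))\cong K_3(\ZZ;\ZZ/p)=0$. This proves the factorisation.

Now let $\Lambda=\mathbf F_p[P^1]/(P^1)^p$. The formula $P^1t^c=ct^{c+p-1}$ in $H^*(\mathbf{CP}^\infty;\mathbf F_p)$ shows that $H^*P'$ is a cyclic $\Lambda$-module of length $p-2$. It also shows that $H^*P$ is the sum of $H^*P'$ and a free module. The periodic resolution of $H^*P'$ shows that $\mathrm{Ext}_\Lambda(H^*P',\mathbf F_p)$ is free over $\mathbf F_p[b_0]$, on a class $g_0$ of filtration $0$ and a class $g_1$ of filtration $1$. This module injects into $\mathrm{Ext}_\Lambda(H^*P,\mathbf F_p)$.

We detect homotopy classes by mapping the Adams--Novikov $E_2$-term to $\mathrm{Ext}_\Lambda$ by Thom reduction. This map is multiplicative and sends $\beta$ to a unit multiple of $b_0$. The bottom cell of $P'$ is detected by $g_0$. The class $\alpha_1$ on the top cell lifts to $\pi_{b-2p-1}P'$, because its boundary vanishes by (V). In the mapping cone of this lift, $P^1$ is nonzero on the top class of $P'$. So the lift is detected by $g_1$.

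Let $\kappa_0$ be the image in $\pi_*\HH$ of this lift, or of $\beta$ on the bottom cell, according to the value of $j_0$. The composite
\[P'\to\HH\xrightarrow{\,1-\iota\,}\HH\to P\]
has degree $2$ on the bottom cell, since $\iota=-1$ rationally. As $H^*P'$ is cyclic, the composite induces twice the restriction map in cohomology. So the image of $(\kappa_0-\bar\kappa_0)\beta^k$ in $\pi_*P$ is detected by a unit multiple of $g_1b_0^k$ or $g_0b_0^{k+1}$. It therefore has a nonzero Adams--Novikov representative of filtration at most $166$. Differentials for $P$ have length at least $2p-1>166$ by sparseness, so this representative is not a boundary.
\end{proof}

\subsection{Diffeomorphisms of discs}

A family $\phi_\br\in\Diff^c(\RR^d)$ over $S^l$ defines a diffeomorphism $(\br,x)\mapsto(\br,\phi_\br(x))$ of $\RR^{l+d}$, and so a homotopy sphere $\Sigma_\phi\in\Theta_{l+d+1}$.

\begin{lma}\label{lma:diffeos}
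For $d\geq b$ and $ab>d+1$ there are classes $\phi(d,a)\in\pi_{ab-d-1}\Diff^c(\RR^d)$, of order dividing $p$, whose homotopy spheres represent $\beta^a$ modulo $2$-torsion in any framing. They satisfy $\phi(d,a)\circ\beta=\phi(d,a+1)$ whenever the left side is defined. If $d>b$, they are represented by diffeomorphisms preserving the last coordinate.
\end{lma}
\begin{proof}
Morlet's theorem identifies $\pi_l\Diff^c(\RR^d)$ with $\pi_{l+d+1}(\Top(d)/O(d))$, compatibly with the Gromoll maps and the maps to $\Theta_{l+d+1}$ \cite{BL}. The map $\Top(d)/O(d)\to\Top/O$ is $(d+2)$-connected \cite{KS}. So a $p$-torsion homotopy sphere representing $\beta$ \cite{KM} lifts uniquely to $\pi_b(\Top(d)/O(d))$. Precompose this lift with $\beta^{a-1}$. The image in $\pi_*(G/O)$ is that of $\beta^a$, and the image of $J$ is $2$-torsion in even degrees. For the last claim, $\phi(d,a)$ is the image of $\phi(d-1,a)$ under the Gromoll map.
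\end{proof}

\subsection{A family of knots}

\begin{prp}\label{prp:knot}
Let $j_0,\kappa_0$ be as in Proposition \ref{prp:class}, and put $n=10b+j_0$. There is a family over $S^b$ of Lagrangian embeddings $e^1_\bs\colon\RR^n\to T^*\RR^n$, equal to the zero-section outside a compact set, whose total suspension carries $\kappa_0\beta^{11}$.
\end{prp}
\begin{proof}
Put $\nu=4b$. By Theorem \ref{thm:tubes}(ii), $\kappa_0$ is represented by tube functions on $\RR^\nu$. Precompose with $\beta^6$ to get a family $q_{c,\bs}$, with $(c,\bs)\in\RR^{5b+j_0}\times\RR^b$, which equals $Q$ outside a compact set. The normalised gradients form a family of self-maps of $S^{\nu-1}$. This family is nullhomotopic, because $\pi^s_{j_0}$ has no $p$-torsion by (V) and we have precomposed with $\beta$.

Let $\varpi\colon M\to S^{\nu-1}$ be the $S^{b+1}$-bundle with clutching function $\phi(b+1,5)$. Then $M$ is the connected sum of $S^{\nu-1}\times S^{b+1}$ with the associated homotopy sphere. So it has a framing with $[M]=\beta^5$ modulo $2$-torsion. Choose an open embedding $M\times\RR^{5b+j_0}\subset\RR^n$ inducing this framing. For $\mu\in M$, set
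\[G_\bs(\mu,c,\zeta)=q_{c,\bs}(\zeta)-\langle v,\zeta\rangle+\tfrac14Q(v).\]
Here $v=\exp(Cc_1)\varpi(\mu)$ near the support of $q-Q$, and $v$ is cut off to zero further out. Where $q=Q$, this function generates the zero-section whatever $v$ is.

Elsewhere, write $\zeta=\exp(Cc_1)\zeta_0$. The critical point equation becomes $\nabla q_{c,\bs}(\zeta_0)=\varpi(\mu)$, so $\zeta_0$ lies in a compact set independent of $C$. The $\mu$-derivatives of $\nabla_\zeta G$ span $\varpi(\mu)^\perp$, and its $c_1$-derivative is a positive multiple of $-C\varpi(\mu)+O(1)$. So for large $C$ the critical locus is cut out transversely.

At a given point of the base, the momentum $\partial_\mu G$ determines the component of $\zeta_0$ orthogonal to $\varpi(\mu)$. The momentum $\partial_{c_1}G$ determines
\[\partial_{c_1}q_{c,\bs}(\zeta_0)-C\langle\varpi(\mu),\zeta_0\rangle.\]
On a fixed ball, this is strictly monotone along lines parallel to $\varpi(\mu)$ once $C$ is large. So the generated Lagrangian is embedded.

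The critical locus over $(c,\bs)$ is the pullback of the bundle $M$ along the normalised gradient of $q_{c,\bs}$. A nullhomotopy of the gradients therefore parametrises our Lagrangians as required. Their total suspension is generated by $G$, with $\bs$ regarded as a base variable. It carries $\kappa_0\beta^6[M]=\kappa_0\beta^{11}$.
\end{proof}

\section{Proof of Theorem \ref{thm:graph}}\label{sec:main}

Fix $j_0$, $\kappa_0$ and $n=10b+j_0$. Put $m=14b$, and let $a=42$ if $j_0$ is odd and $a=41$ if $j_0$ is even. Let $X=\CC^n$ have coordinates $(x,y)$, and let $Z=\CC^m$ have coordinates $z=(u,\eta)$. We regard $X$ as the cotangent bundle of $V=\{x=0\}$ when discussing knots, and of $\{y=0\}$ when lifting diffeomorphisms. Our two inputs are the following.
\begin{itemize}
\item The family $e=e^1\circ\beta^{29}$ of embeddings $V\to X$, over $S^k$ with $k=30b$. Its total suspension carries $\kappa:=\kappa_0\beta^{40}$, by pulling back the generating function.
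\item The family $\phi=\phi(n,a)$ over $S^l$ with $l=ab-n-1$. We take it to be supported in $\{|x|<1/4\}$ and to preserve the last coordinate.
\end{itemize}
Note that $k,l>2m$.

After rescaling, the knotting takes place inside the \emph{slab} $\{|y|<1\}$. Extend the $e_\bs$ to Weinstein neighbourhoods. After a dilation in $x$, these are symplectic embeddings $\tilde e_\bs$ of $U=\{|x|\leq R\}$. We call an embedding \emph{admissible} if it maps the slab into itself and is the inclusion near the boundary of the slab and outside it. The $\tilde e_\bs$ may be taken admissible.

Isotopy extension along the last parameter gives $f_\bs\in\cS_n$, $\bs\in I^k$, supported in the slab, with $f_\bs|_U=\tilde e_\bs$. We have $f_\bs=\id$ on $\partial I^k$, except on the face $s_k=1$, where $f_\bs$ is only the identity on $U$. Conjugating by dilations in $x$ lets us take $R$ as large as we please.

\subsection{Unknotting in higher codimension}

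\begin{lma}\label{lma:unknot}
\begin{enumerate}[(i)]
\item For every ball $B\subset Z$, the family $\tilde e_\bs\times\id\colon U\times B\to X\times Z$ is nullhomotopic through admissible symplectic embeddings.
\item The family $\phi_\br\times\id$ is nullhomotopic in the group of diffeomorphisms of $\RR^n\times\RR^m$ which are the identity for $|x|\geq1$.
\end{enumerate}
\end{lma}
\begin{proof}
It suffices to treat $e^1\circ\beta$, over $S^{2b}$, and $\phi(n,13)$, over $S^{13b-n-1}$. Both have order dividing $p$, and our families are pulled back from them.

Let $E$ be $\CC^n$ or $\RR^n$, and let $\psi\colon\RR^n\to E$ be an embedding which is the inclusion at infinity. For $0\leq t\leq\pi/2$, consider
\[\psi^t(v)=\big(\cos^2t\,\psi(v)+\sin^2t\,v,\ \sin t\cos t\,(v-\psi(v))\big)\in E\times E.\]
Up to a rotation this is $(\cos t\,\psi(v),\sin t\,v)$. So it is an embedding, and it is isotropic if $\psi$ is. It joins $\psi$ to the inclusion, and is stationary wherever $\psi(v)=v$. Since $m\geq n$, it is available in both cases.

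(i) Conjugating by the conformally symplectic dilation $(x,y,z)\mapsto(tx,y,\sqrt t\,z)$ reduces the claim to a thin neighbourhood of $V\times\{0\}$. By the isotropic neighbourhood theorem in families, we need only contract the isotropic embeddings together with their symplectic normal framings. The formula contracts the embeddings inside the slab. What remains is a class in $\pi_{2b+n}U(m)$, depending homomorphically on the family. This group is stable, hence torsion-free, so the class vanishes.

(ii) By the formula and isotopy extension, we may assume that the diffeomorphisms fix $\RR^n\times\{0\}$ pointwise. Conjugation by dilations in $u$ deforms them to maps $(x,u)\mapsto(x,A(x)u)$ with $A(x)$ linear. What remains is a class in $\pi_{13b-1}O(m)$. This stable group has no odd torsion, so the class vanishes.
\end{proof}

\subsection{Deforming the graph of the cotangent lift}

The function $\langle y',\phi_\br(x)\rangle$ generates the graph of the cotangent lift $g_\br$ of $\phi_\br$. This family of symplectomorphisms need not contract, but its graphs do, in the following controlled way.

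\begin{lma}\label{lma:S}
There are functions $S_{\br,t}(x,y')$, $(\br,t)\in I^l\times I$, such that:
\begin{enumerate}[(i)]
\item $S_{\br,0}=\langle y',\phi_\br(x)\rangle$;
\item $S_{\br,t}=S_\Delta$ if $t=1$, or $\br\in\partial I^l$, or $|x|\geq1$;
\item for $|y'|\geq1$, $S_{\br,t}$ is homogeneous of degree one in $y'$ and $\partial_xS_{\br,t}\neq0$.
\end{enumerate}
\end{lma}
\begin{proof}
Let $D$ be the closed unit ball in $\RR^n$. For a unit vector $c$, let $\mathcal P_c\subset\Diff(D)$ consist of the diffeomorphisms which are the identity near the hemisphere $\{\langle c,x\rangle\leq0\}\cap\partial D$. Restriction to a neighbourhood of this hemisphere is a fibration with fibre $\mathcal P_c$. Its base is equivalent to the frame bundle $O(n)$ of $\partial D$. Hence $\mathcal P_c\to\Diff(D)/O(n)$ is a weak equivalence.

So the bundle over $S^{n-1}$ with fibres $\mathcal P_c$ is fibrewise equivalent to a trivial one, and the section $c\mapsto\phi_\br$ corresponds to a constant section. When $c$ is the last basis vector, $\mathcal P_c$ is the pseudoisotopy group of $D^{n-1}$. There the family $\phi_\br$ is nullhomotopic: it preserves levels, so it can be slid out through the top. It follows that there are nullhomotopies $\psi_{\br,t,c}\in\mathcal P_c$ depending smoothly on $c$.

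Flatten the upper hemisphere to identify $D$ with $D\cap\{\langle c,x\rangle\leq1/2\}$. Do this equivariantly in $c$, and by the identity on the support of $\phi$. Then $\psi_{\br,t,c}$ extends by the identity to the half-space $\{\langle c,x\rangle\leq1/2\}$. The function $\langle c,\psi_{\br,t,c}\rangle$ has no critical points and equals $1/2$ on the boundary. A modification in a collar, which is a contractible choice, makes it equal to $\langle c,x\rangle$ near the boundary. We extend it by $\langle c,x\rangle$.

This defines $S$ for $|y'|=1$, and so for $|y'|\geq1$ by homogeneity. For $|y'|\leq1$, interpolate with $\langle y',(1-t)\phi_\br(x)+tx\rangle$.
\end{proof}

\subsection{A relative homotopy class}

Suppose we have a cube of Lagrangians $\Gamma=\Gamma_S$ and symplectomorphisms $f$, such that $(f\times f)\Gamma$ and $\Gamma$ agree outside a compact set. A \emph{straightening} is a family of symplectomorphisms $\Psi$ of the product, of arbitrary support, with $\Psi(\Gamma)=\Delta$. It gives a family of knots
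\[[f,S]:=\Psi\big((f\times f)\Gamma\big),\]
which is trivial wherever $f\times f$ preserves $\Gamma$. One straightening is the shear $\Psi_S$ by $-d(S-S_\Delta)$. If $\Gamma$ is the graph of $g$, then $\id\times g^{-1}$ is another, and for it the knot is the graph of $g^{-1}fgf^{-1}$.

Two straightenings which agree on a face of the cube differ by a family preserving $\Delta$. That family contracts when the cube is retracted onto the face. So the homotopy classes below do not depend on how a straightening is extended from a face.

Apply this to $f_\bs$ and $S_{\br,t}$, with the straightening
\begin{equation}\label{eq:straight}
(\id\times g_\br^{-1})\circ\Psi_{S_{\br,0}}^{-1}\circ\Psi_{S_{\br,t}}.
\end{equation}
By Lemma \ref{lma:S}(iii), the part of $\Gamma_S\cap\{|x|\leq1\}$ on which $|y|\leq1$ or $|y'|\leq1$ is compact. So $[f,S]$ is defined. The coordinate $x'=\partial_{y'}S$ is bounded on $\{|x|\leq1\}$, so for large $R$ the knots are trivial on the face $s_k=1$. They are trivial on all other faces except $t=0$, where they are graphs. We obtain
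\[\Omega:=[f,S]\in\pi_{k+l+1}(\cK_{2n},\cS_n).\]
We now compute $\sigma\Omega$ in two ways.

\begin{lma}\label{lma:first}
$\sigma\Omega=0$ in $\pi_{k+l+1-2m}(\cK_{2n+2m},\cS_{n+m})$.
\end{lma}
\begin{proof}
We first give $S-S_\Delta$ compact support. Let $\chi$ be a cut-off function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. In $S_{\br,t}(x,y')$, replace the last parameter $r_l$ by $\chi(T^{-1}\log|y'|)\,r_l$, and call the result $S'$. Take $T$ large.

At $t=0$ the mixed Hessian of $S'$ is $D\phi+O(1/T)$, so $\Gamma_{S'}$ is still the graph of a symplectomorphism. Use it in \eqref{eq:straight}. Nothing has changed on the compact region where the knotting happens, so $[f,S']$ is the same family of knots. On the face $r_l=1$, $S'$ need not equal $S_\Delta$. However, $\Gamma_{S'}$ agrees there with $\Delta$ wherever $|y|\leq1$ or $|y'|\leq1$. So on that face it is preserved by $F\times F$ for \emph{every} $F$ supported in the slab.

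Now suspend the first $2m$ coordinates of $\br$. Write $\br=(\br',\br'')$ and put
\[\hat S=S'_{(\epsilon(u,\eta'),\br''),t}(x,y')+\langle u,\eta'\rangle.\]
For small $\epsilon$, $\Gamma_{\hat S}$ is a graph when $t=0$. The property of the face $r_l=1$ persists. Both $\Gamma_{\hat S}$ and its straightening \eqref{eq:straight} are $O(\epsilon)$-close to the corresponding fibrewise objects over $Z$. So Remark \ref{rmk:slow}(a) gives $\sigma\Omega=\pm[f\times\id,\hat S]$.

Choose a ball $B\subset Z$ such that $\Gamma_{\hat S}$ agrees with $\Delta$ outside $(U\times B)^2$. By Lemma \ref{lma:unknot}(i) and isotopy extension, there are symplectomorphisms $F^\tau_\bs$ of $X\times Z$, for $\tau\in[0,1]$, with these properties:
\begin{itemize}
\item they are supported in the slab;
\item $F^\tau_\bs=f_\bs\times\id$ if $\tau=0$ or $\bs\in\partial I^k$;
\item $F^1_\bs$ is the identity on $U\times B$.
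\end{itemize}
(The Hamiltonians can be taken to vanish for $|y|\geq1$, as that region is connected.) Then $[F^\tau,\hat S]$ is trivial on every face except $t=0$, where it consists of graphs. It is trivial everywhere when $\tau=1$. So it is a nullhomotopy of the relative class.
\end{proof}

For the second computation, suspend the first $2m$ coordinates of $\bs$ to get $F=\sigma f$, a family over $I^{k-2m}$. By Remark \ref{rmk:slow}(b), $F$ is the identity on $U\times Z$ over the face $s_k=1$. It is the identity over the other faces.

By Lemma \ref{lma:unknot}(ii), there is a homotopy $\Phi_{\br,t}$, $-1\leq t\leq0$, from the identity to $\phi_\br\times\id$. Write $\xi=(y',\eta')$ and define
\[\tilde S_{\br,t}=\begin{cases}\langle\xi,\Phi_{\br,t}(x,u)\rangle,&-1\leq t\leq0,\\ S_{\br,t}(x,y')+\langle u,\eta'\rangle,&0\leq t\leq1.\end{cases}\]
This equals $S_\Delta$ on the whole boundary of the $(\br,t)$-cube. So $[F,\tilde S]$ is an \emph{absolute} class in $\pi_{k+l+1-2m}\cK_{2n+2m}$.

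\begin{prp}\label{prp:graph}
The class $[F,\tilde S]$ lies in the image of $\pi_{k+l+1-2m}\cS_{n+m}$.
\end{prp}
\begin{proof}
For $t\leq0$, $\Gamma_{\tilde S}$ is the graph of the cotangent lift of $\Phi_{\br,t}$. Straightening by the inverse of that lift makes this part of the family consist of graphs. For $t\geq0$, use the product of \eqref{eq:straight} with the identity. By Remark \ref{rmk:slow}(a), this part represents $\pm\sigma\Omega$. So the image of $[F,\tilde S]$ in the relative group is $\pm\sigma\Omega$, which vanishes by Lemma \ref{lma:first}. The claim follows from the exact sequence of the pair.
\end{proof}

\subsection{Two framed manifolds}

From now on we straighten by the shear, and we suspend the parameters $(\br,t)$. That is, we regard $\tilde S$ as a single function on $\RR^d\times W$. Here $(\br,t,x)\in\RR^d$ with $d=l+1+n=ab$, and $w=(y',u,\eta')\in W:=\RR^n\times Z$. It generates a Lagrangian
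\[\Gamma\subset T^*\RR^{l+1}\times\overline{(X\times Z)}\times(X\times Z),\qquad\Gamma\cong\RR^d\times W.\]
Consider the two maps $\Gamma\to W$ given by the left and right factors:
\[\lambda=(y,u,\eta),\qquad\rho=(y',u',\eta').\]
Both equal $w$ when $(\br,t,x)$ is outside a compact set, and both are proper over compact sets of such parameters.

Call a map $\mu\colon\RR^d\times\RR^h\to\RR^h$ \emph{tame} if, outside a compact set, its zero set is $\RR^d\times\{0\}$ and $\mu$ is the projection near that zero set. After a perturbation, the zero set is a framed manifold which is standard at infinity. Closing it up gives a class $[\mu]\in\pi_d^s$, invariant under tame homotopies.

\begin{lma}\label{lma:degrees}
Modulo $2$-torsion, $[\rho]=\pm\beta^a$ and $[\lambda]=-[\rho]$.
\end{lma}
\begin{proof}
Let $\theta(\Phi)$ be the class of the map which equals the $\RR^m$-component $\Phi_{\br,t}(x,u)_u$ for $t\leq0$, and equals $u$ for $t\geq0$. Since $\rho$ is this map together with $\xi$, we have $[\rho]=\theta(\Phi)$. For $t\leq0$ the zero set is parametrised by $(\br,t,x)\mapsto\Phi_{\br,t}^{-1}(x,0)$. At $t=0$ it is glued to the standard half by $\phi^{-1}$. So it closes up to the homotopy sphere $\Sigma_\phi$, with an orientation sign which does not depend on $\Phi$. By Lemma \ref{lma:diffeos}, modulo $2$-torsion we get $\theta(\Phi)=\pm\beta^a$ and $\theta(\Phi^{-1})=-\theta(\Phi)$.

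It remains to show that $[\lambda]=\theta(\Phi^{-1})$. The zeros of $\lambda$ have $u=0$. So $[\lambda]$ is the class of $\xi\mapsto\nabla\tilde S(x,0;\xi)$, where the gradient is taken in $(x,u)$. By a tame homotopy, replace $S$ on $\{|y'|\leq1\}$ by its homogeneous extension. Choose vector fields $A_\xi$ on $\RR^n\times\RR^m$, homogeneous of degree one in $\xi$, along which $\tilde S(\cdot\,;\xi)$ strictly increases for $\xi\neq0$, as follows.
\begin{itemize}
\item For $t\leq0$, take $A_\xi=(D\Phi)^{-1}\xi$.
\item For $t\geq0$, take $A_\xi=(A_{y'}(x),\eta')$. Here $A_{y'}$ is gradient-like for $S(\cdot,y')$, equals $(D\phi)^{-1}y'$ at $t=0$, and equals $y'$ in the cases listed in Lemma \ref{lma:S}(ii). This is a convex choice.
\end{itemize}
The linear homotopy from $\nabla\tilde S$ to $A_\xi$ has zeros only at $\xi=0$. The same holds for
\[\mu_\tau(\xi)=\tau^{-1}\big(\mathrm{Fl}^\tau_{A_\xi}(x,0)-(x,0)\big),\qquad0<\tau\leq1,\]
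because $\tilde S$ increases along the flow. As $\tau\to0$, $\mu_\tau$ tends to $A_\xi(x,0)$. These homotopies are tame, so $[\lambda]=[\mu_1]$.

The $\RR^n$-component of $\mu_1$ is $y'+O(1)$. For $t\leq0$ this holds because $\Phi$ moves $x$ by a bounded amount. For $t\geq0$ it holds because flow lines with $|y'|=1$ spend a bounded time in $\{|x|\leq1\}$. The $\RR^m$-component of $\mu_1$ is $\eta'$ for $t\geq0$, and $\Phi^{-1}(\Phi(x,0)+\xi)_u$ for $t\leq0$.

Deform the first component linearly to $y'$. Then deform the argument $\Phi(x,0)+\xi$ linearly to $(x,\eta')$. Throughout, $y'$ is bounded on the zero set. For large $|x|$ it follows that the only zero is $\xi=0$. For bounded $|x|$, the properness of $\Phi$ bounds $\eta'$ as well. So these homotopies are tame. They end at $(y',\Phi^{-1}(x,\eta')_u)$, whose class is $\theta(\Phi^{-1})$.
\end{proof}

\subsection{Identifying the knot}

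\begin{prp}\label{prp:identify}
The total suspension of $[F,\tilde S]$ is isotopic to a knot carrying $\pm(\kappa-\bar\kappa)\beta^a$.
\end{prp}
\begin{proof}
Conjugating $F$ by the dilations $(x/t,ty,z)$ and $(x,ty,\sqrt t\,z)$, we may take $R$ as large as we like and $F$ supported in $\{|(y,z)|\leq\delta\}$ with $\delta$ as small as we like. We may therefore change $\tilde S$ on any compact subset of $\{|x|<1\}$ without changing the class.

\emph{Separating the two factors.} Make $\tilde S$ equal to $S_\Delta$ near $w=0$, and generic elsewhere. Then
\[\rho^{-1}(0)=(\RR^d\times\{0\})\sqcup M_\rho,\qquad\lambda^{-1}(0)=(\RR^d\times\{0\})\sqcup M_\lambda,\]
where $M_\rho$ and $M_\lambda$ are closed framed manifolds representing $[\rho]$ and $[\lambda]$. They are disjoint, since a common zero of $\lambda$ and $\rho$ has $w=0$. Near $w=0$, $F\times F$ preserves $\Gamma$. So for small $\delta$, $(F\times F)\Gamma$ is obtained from $\Gamma$ by applying $F$ to the right factor near $M_\rho$ and to the left factor near $M_\lambda$.

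Forgetting the right factor is injective on $M_\rho$, because $\xi=0$ there. Forgetting the left factor is injective on $M_\lambda$ for generic $\tilde S$, by multijet transversality. Indeed, a double point consists of two points with $u=0$ and the same $(\br,t,\xi)$, so it depends on $l+1+3n+m$ parameters. The gradient in $(x,u)$ must vanish at both points, and the derivatives in $(\br,t,\xi)$ must agree. That is $l+1+3n+3m$ conditions.

\emph{A normal form.} Consider $M=M_\rho$. Write the ambient space as $Y\times Z\times T^*V$, where $Z\times T^*V$ is the right factor. Near $M$, the map $\rho$ is a submersion. So the reduction of $\Gamma$ at $y'=0$ is a Lagrangian $\Gamma^0\subset Y\times Z$ which submerses onto $Z$. By linear algebra, $\Gamma^0\to Y$ is a coisotropic immersion whose characteristic leaves are the fibres over $Z$. It is injective on $M$, hence an embedding near $M$.

The coisotropic neighbourhood theorem now gives a chart on $Y$, modelled on a neighbourhood of $M$ in $T^*M\times\overline Z$, in which $\Gamma^0=M\times\Delta_Z$. A change of chart on $Y$ commutes with the action of $F$ on the right factor. In this chart, $\Gamma$ is near $M$ the graph of $dH$ over $M\times\Delta_Z\times V$, for a function $H$ which vanishes on $\{y'=0\}$.

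Let $\Gamma_\tau$ be the graph of $\tau\,dH$, $0\leq\tau\leq1$. On each $\Gamma_\tau$ the map $\rho$ is a submersion near $M$ with zero set $M$. So for small $\delta$, $(\id\times F)\Gamma_\tau$ is a compactly supported modification of $\Gamma_\tau$. It is trivial over $\partial I^{k-2m}$, since $|x'|\leq R$ on $\Gamma_\tau$. Shearing by $(1-\tau)\,dH$ turns these into an isotopy of modifications of $\Gamma$.

Along this isotopy, $\rho$ is small and the $Y$-coordinate is close to the image of $M$. The isotopy does not meet the rest of the knot. Indeed, $\lambda$ is a function on $Y$ which is nonzero on $M$, whereas it is small both near $w=0$ and on the modification near $M_\lambda$.

At $\tau=0$ the modification is $M\times(\id\times F)(\Delta_Z\times V)$. By Remark \ref{rmk:slow}(a), the second factor is isotopic to the suspension of the knots $e_\bs(V)$ over $2m$ parameters, rescaled to lie over a small ball in $W$. Shrink it along the cotangent fibres. By uniqueness of Weinstein neighbourhoods, it becomes the product of $M$ with that suspension, placed in $T^*(\RR^d\times W)$ using the framing of $M$ given by $\rho$.

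\emph{Conclusion.} Suspend the remaining parameters. By Remark \ref{rmk:carry}, the knot over a neighbourhood of $M_\rho$ carries $\kappa[\rho]$. The same argument applies to $M_\lambda$ with the two factors exchanged. Exchanging them reverses the symplectic form and fixes the base $W$, so it produces the mirror knot. That knot carries $\bar\kappa[\lambda]$. The two regions are disjoint, and $\kappa$ has odd order. So Lemma \ref{lma:degrees} gives the total
\[\kappa[\rho]+\bar\kappa[\lambda]=\pm(\kappa-\bar\kappa)\beta^a.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:graph}}\label{sec:end}

Put $j=j_0+(40+a)b$. Thus $j=83b-2p-1$ or $j=82b+2p-6$, and these are the two values of $2N+i$ in the statement. Modulo $2p-2$, the pair $(j,j+1)$ is congruent to $(-169,-168)$ or $(-168,-167)$, and in both cases $j+1<83b$. By (V),
\begin{equation}\label{eq:vanish}
\pi^s_j\text{ and }\pi^s_{j+1}\text{ have no $p$-torsion.}
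\end{equation}

By Proposition \ref{prp:class}, $\kappa'=(\kappa_0-\bar\kappa_0)\beta^{40+a}$ has order $p$ in $\pi_j\cH$. By \eqref{eq:vanish} and Theorem \ref{thm:tubes}(i), it has order $p$ in $\pi_j\cT$. By Theorem \ref{thm:tubes}(iii), the image of $\pi_jBO$ is infinite cyclic or a $2$-group. So it contains no multiple $r\kappa'$ with $r$ prime to $p$.

Proposition \ref{prp:graph} gives a class in $\pi_{j-2n-2m}\cS_{n+m}$ whose graph is $[F,\tilde S]$. Apply $\sigma$ to it until we reach a class $\gamma\in\pi_i\cS_N$. This does not change the total suspension of the graph. By Proposition \ref{prp:identify}, the total suspension of the graph of $r\gamma$ is isotopic to a knot carrying $\pm r\kappa'$. By Lemma \ref{lma:obstruction}, it is not isotopic to the zero-section. \qed

\section{Proof of Theorem \ref{thm:form}}

Theorem \ref{thm:graph} gives a loop $\gamma_t$, $t\in\RR$, in $\Symp^c(\CC^{N-1})$, with $j=2N-1$. The diffeomorphism $(z,t)\mapsto(\gamma_t(z),t)$ defines an element of $\pi_0\Diff^c(\RR^{2N-1})\cong\Theta_{2N}$ \cite{Cerf}. This group has order prime to $p$, by \eqref{eq:vanish} and \cite{KM}. Replacing $\gamma$ by a multiple prime to $p$, we may assume that the element is trivial.

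Let $H_t$ be the compactly supported Hamiltonian of the loop. With the appropriate sign convention,
\[g(z,t,s)=\big(\gamma_t(z),\,t,\,s-H_t(\gamma_t(z))\big)\]
is a symplectomorphism of $\CC^{N-1}\times\CC$. Run a smooth isotopy from the identity to $(z,t)\mapsto(\gamma_t(z),t)$ along the $s$-axis, and then turn on the shear by $H$ slowly. This gives a diffeomorphism $\Xi$ which equals $g$ for $s\gg0$ and is supported in $K\times[0,\infty)$ with $K$ compact. Put $\omega=\Xi^*\omega_0$. It is standard outside a compact set, which is (1).

The obstruction to (2) lies in $\pi_{2N}(SO(2N)/U(N))$. There is a fibration
\[SO(2N)/U(N)\to SO(2N+2)/U(N+1)\to S^{2N}.\]
It places this group in an exact sequence between $\pi_{2N+1}S^{2N}=\ZZ/2$ and $\pi_{2N}(SO/U)=\pi_{2N+1}SO$. Since $2N=83b-2p$ is divisible by four, the last group has order at most two. Now replace $\Xi$ by four copies placed side by side in the $t$-direction. This kills the obstruction and replaces $\gamma$ by $4\gamma$. So (2) holds.

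To prove (3), suppose that $\chi^*\omega=\omega_0$ with $\chi$ compactly supported. Then $\Xi\circ\chi$ is a symplectomorphism of $(\CC^N,\omega_0)$. It equals $g$ for $s\gg0$, and it is the identity for $s\ll0$ and for large $(z,t)$. For $c\in\RR$, consider the Lagrangian plane
\[P_c=\Delta\times\{s=c\}\subset\overline{\CC}{}^{N-1}\times\CC^{N-1}\times\CC.\]
Apply $\id\times(\Xi\circ\chi)$ to $P_c$, and translate the result by $-c$ in the $s$-direction. This gives a path in $\cK_{2N-1}$. For $c\ll0$ it is the zero-section, and for $c\gg0$ it is the suspension of the graph of our loop. That loop is a multiple prime to $p$ of the original $\gamma$, so this contradicts Theorem \ref{thm:graph}. \qed

\section{Proof of Theorem \ref{thm:symp}}

Theorem \ref{thm:graph} gives $\gamma\in\pi_0\Symp^c(\CC^N)$, with $j=2N$. Here $2N=82b+2p-6$ is divisible by four, so $bP_{2N+2}$ has order at most two. By \eqref{eq:vanish} and \cite{KM}, the order $r$ of $\Theta_{2N+1}\cong\pi_0\Diff^c(\RR^{2N})$ is prime to $p$. So $\gamma^r$ is smoothly isotopic to the identity with compact support. Its graph is knotted by Theorem \ref{thm:graph}, so there is no such isotopy through symplectomorphisms. \qed

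\section{Open questions}

\begin{quest}
What is the lowest dimension in which Theorem \ref{thm:form} holds? Our construction uses exotic spheres and the stable range for $h$-cobordisms, so it says nothing about $\RR^6$.
\end{quest}

\begin{quest}
Is there a symplectic form on $\RR^{2N}$, standard at infinity, which is not symplectomorphic to $\omega_0$ by any diffeomorphism at all?
\end{quest}

\begin{quest}
Can there be infinitely many forms as in Theorem \ref{thm:form} in a single dimension? By Theorem \ref{thm:tubes}(iii), the obstruction used here takes only finitely many values.
\end{quest}

\end{document}
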